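\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\spec}{\mathrm{spec}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ket}[1]{\vert #1\rangle}
\newcommand{\proj}[1]{\vert #1\rangle\langle #1\vert}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Bulk, Edge and Corner Gaps\\ of Frustration-Free Models in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study arbitrary translation invariant, finite-range, frustration-free quantum spin systems on $\Z^d$. A uniform spectral gap in finite volume is known to imply a gap in infinite volume. We prove the converse, up to one exception that we call tunneling. The gap on dilates of a lattice polytope always has a limit. Either it is exponentially small in the size, or it converges to the smallest infinite-volume gap of the corner cones, taken over all finite-energy representations. If the bulk does not tunnel, then all excitations below the bulk gap are exponentially localized at the boundary, the bulk gap bounds the limiting gap on tori from below, and an explicit finite-size criterion converges to the exact bulk gap, whether or not the edges are gapless. It follows that the semidefinite hierarchy of Rai et al.\ converges to the exact gap for injective matrix product states. A spin-$1$ chain shows that tunneling does occur.
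\end{abstract}

\maketitle

\section{Introduction}

A quantum lattice model has several spectral gaps. There is the gap of the infinite system, which enters the definition of a gapped phase. There are also the gaps of finite systems of various shapes and boundary conditions, which are the quantities one can compute or estimate. For frustration-free models one relation between them is standard: a uniform lower bound in finite volume passes to the thermodynamic limit \cite{BHNY,BNY}. Most proofs of a gap use this relation together with the martingale method \cite{N96,KL} or a finite-size criterion \cite{Knabe,GM,LM,Anshu}.

Edge states make the opposite direction a real problem. The Product Vacua with Boundary States (PVBS) models can be gapped in the bulk and on boxes while their gap closes on diamonds \cite{BHNY}. Bishop, Nachtergaele and Young \cite{BNY} showed that, when the bulk is gapped, the single species model is gapless on a half-space for exactly one orientation of the boundary. A free fermion example with a gapless edge is given in \cite{BDF}. Since the methods above rely on finite systems with open boundaries, they inherit the energy of such edge states. The authors of \cite{BNY} avoid this by choosing volumes adapted to the explicit ground states. Warzel and Young \cite{WY,Young} avoid it by finding invariant subspaces that contain the edge states. Both approaches use special features of the model.

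Three general questions remain. Does the finite-volume gap have a thermodynamic limit, and do infinite systems determine it? Are all excitations below the bulk gap edge states? Is there a finite computation that detects the bulk gap regardless of the edges? A form of the last question was posed by Rai et al.\ \cite{Rai}, who introduced a hierarchy of semidefinite lower bounds and asked whether it converges to the gap. For general, frustrated interactions, Xu et al.\ \cite{Xu} proved that the bulk gap admits convergent upper bounds but no algorithm for convergent lower bounds.

In this work we answer the three questions for translation invariant, finite-range, frustration-free interactions in every dimension. The limit of the gap on polytopes always exists. The remaining answers are affirmative unless local gaps are exponentially small, and we show by example that this exception is necessary. Excluding it is a weaker requirement than the polynomial local gap condition of the stability theory \cite{MZ,NSY24}. We make no assumption of local topological order or of uniqueness of the ground state, and we do not need to know the ground states.

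\section{Definition of the Models and Main Results}

\subsection{Frustration-free models on general domains}
Each site of $\Z^d$ carries a copy of a fixed finite-dimensional Hilbert space, and $\cA_D$ denotes the quasi-local algebra of $D\subset\Z^d$. Distances are measured in the maximum norm. We write $B_R(x)$ for the ball of radius $R$ about $x$, and $B_R=B_R(0)$. Let $\Phi\ne0$ be a translation invariant interaction with
\[
\Phi(X)\in\cA_X,\qquad 0\le\Phi(X)\le 1,\qquad \Phi(X)=0\ \text{ if }\ \mathrm{diam}\,X>r .
\]
A set $X$ with $\Phi(X)\ne0$ is called a \emph{term}. For finite $\Lambda$ let $H^\Lambda=\sum_{X\subset\Lambda}\Phi(X)$, and let $G^\Lambda$ be the projection onto $\ker H^\Lambda$. The model is frustration-free, that is, $G^\Lambda\neq0$ for all $\Lambda$. For an operator $H\geq 0$ we set $\gamma(H)=\inf(\spec(H)\setminus\{0\})$, with $\inf\emptyset=\infty$.

A representation $\pi$ of $\cA_D$ has \emph{finite energy} if the closed quadratic form
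\begin{equation}\label{form}
q(\psi)=\sum_{X\subset D}\langle\psi,\pi(\Phi(X))\psi\rangle
\end{equation}
is finite on a dense set. The form then defines a self-adjoint operator $H_\pi\ge0$. The GNS representation of a zero-energy state has finite energy, and in that case $H_\pi$ is the GNS Hamiltonian. Sectors containing a kink or an anyon are further examples. The \emph{gap of the domain} $D$ is
\[
\gamma(D)=\inf\{\gamma(H_\pi):\ \pi\text{ is a finite-energy representation of }\cA_D\}.
\]
For finite $D$ this is the smallest nonzero eigenvalue of $H^D$. We call $\gamma(\Z^d)$ the \emph{bulk gap}. Remark \ref{rem:kink} shows why ground state representations alone do not suffice.

For finite sets $V\subset W$, let $\kappa(V,W)$ be the largest $\kappa$ such that $H^W\ge\kappa(1-G^V)$. Then $\kappa(V,W)\ge\gamma(W)$, and $\kappa(V,W)$ decreases as $V$ grows. We say that $D$ \emph{tunnels} if there are $C,c>0$ such that, for all sufficiently large $R$,
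\begin{equation}\label{tunnel}
\kappa(D\cap B_R,W)\le C|W|e^{-cR}\qquad\text{for all finite $W$ with } D\cap B_R\subset W\subset D .
\end{equation}
This property is invariant under translations of $D$. It requires states of exponentially small energy that differ from all ground states well inside $W$. Taking $W=D\cap B_R$, we see that $D$ does not tunnel if $\gamma(D\cap B_R)\ge e^{-o(R)}$ along some sequence of radii. In particular, edge states with polynomially small energies are allowed.

\subsection{Summary of Results}
Let $P\subset\mathbb{R}^d$ be a convex polytope with non-empty interior and vertices in $\Z^d$. The \emph{corner cone} at a vertex $p$ is $C_p=\Z^d\cap\{t(y-p):t\ge0,\ y\in P\}$. For a cube the corner cones are the orthants.

\begin{theorem}[Convergence of the Gap]\label{thm:limit}
Let $\Lambda_L=LP\cap\Z^d$ for $L\in\mathbb{N}$. Then $\lim_{L\to\infty}\gamma(\Lambda_L)$ exists. Either there are $C,c>0$ such that $\gamma(\Lambda_L)\le Ce^{-cL}$ for all large $L$, or
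\[
\lim_{L\to\infty}\gamma(\Lambda_L)=\min_{p}\gamma(C_p).
\]
\end{theorem}

The proof also shows that the gap of a corner cone is at most that of each adjacent half-space, and at most the bulk gap. Thus the right side is the least of the corner, edge and bulk gaps. A gap that closes more slowly than exponentially is always caused by a gapless infinite system.

Theorem \ref{thm:limit} follows from a statement about arbitrary domains, finite or infinite. We write $D_n\to D$ if for each $R$ one has $D_n\cap B_R=D\cap B_R$ for all large $n$. A \emph{limit domain} of a sequence of non-empty sets $D_n$ is a limit of translates $D_{n_k}-x_k$ with $x_k\in D_{n_k}$ and $n_k\to\infty$.

\begin{theorem}[Limit Domains]\label{thm:domains}
Every sequence of non-empty sets $D_n\subset\Z^d$ has a limit domain $D$ that either tunnels or satisfies $\gamma(D)\le\liminf_n\gamma(D_n)$.
\end{theorem}

The next two theorems concern the bulk gap. They place no condition on the boundary.

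\begin{theorem}[Edge Localization]\label{thm:edge}
Suppose that $\Z^d$ does not tunnel, and let $0\le E<\gamma(\Z^d)$. There are $C,\mu>0$ such that for every $D\subset\Z^d$, every finite-energy representation $\pi$ of $\cA_D$, every $\psi$ in the range of $\one_{[0,E]}(H_\pi)$ and every term $X\subset D$,
\[
\langle\psi,\pi(\Phi(X))\psi\rangle\le Ce^{-\mu\,\dist(X,\Z^d\setminus D)}\langle\psi,H_\pi\psi\rangle .
\]
\end{theorem}

Set $n'=n-\lceil\sqrt n\,\rceil$. For $n$ so large that $n'\ge r$, let $\beta_n$ be the largest number $\beta$ such that
\begin{equation}\label{beta}
(H^{B_n})^2+\tfrac1n H^{B_n}\ \ge\ \beta\,H^{B_{n'}} .
\end{equation}
This is a generalized eigenvalue problem on one box. The ordinary gap of the box is the best constant in $(H^{B_n})^2\ge\beta H^{B_n}$. In \eqref{beta}, energy located near the boundary is omitted from the right side. Let $\gamma^{\rm per}_L$ be the smallest nonzero eigenvalue of the Hamiltonian on the torus $(\Z/L\Z)^d$.

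\begin{theorem}[A Complete Criterion for the Bulk Gap]\label{thm:criterion}
There is a constant $K_*$, depending only on $d$ and $r$, such that for all $n$ as above and all $L\ge4n+2$,
\begin{equation}\label{knabe}
\min\{\gamma(\Z^d),\gamma_L^{\rm per}\}\ \ge\ b_n:=\Big(1-\frac{K_*}{\sqrt n}\Big)\beta_n-\frac{K_*}{n}.
\end{equation}
If $\Z^d$ does not tunnel, then
\[
\lim_{n\to\infty}\beta_n=\lim_{n\to\infty}b_n=\gamma(\Z^d),\qquad\text{and hence}\qquad\liminf_{L\to\infty}\gamma_L^{\rm per}\ge\gamma(\Z^d).
\]
\end{theorem}

The last inequality can be strict: in the Ising chain, kinks on a ring come in pairs. It is an equality when there are no charged sectors, as the next result shows.

To state that result we recall the hierarchy of \cite{Rai}, which applies to chains generated by the translates of one term. Let $[H^2]_k$ be obtained from $H^2$ by discarding the products of terms that are too far apart to fit into $k$ sites. The level $k$ value $\delta_k$ is the largest $\delta$ for which $[H^2]_k-\delta H$ is a sum of translates of a non-negative $k$-site operator. The $\delta_k$ are non-decreasing, and $\delta_k\le\gamma_L^{\rm per}$ for large $L$.

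\begin{corollary}\label{cor:sdp}
Suppose that $\Z^d$ does not tunnel.
\begin{enumerate}
\item[(i)] If $d=1$, then $\gamma(\Z)\le\lim_k\delta_k\le\liminf_L\gamma_L^{\rm per}$.
\item[(ii)] Suppose that all large tori have zero-energy states, and that every finite-energy representation of $\cA_{\Z^d}$ is a multiple of the GNS representation of one pure zero-energy state $\omega$. Then $\gamma_L^{\rm per}$, $\beta_n$ and, for $d=1$, $\delta_k$ all converge to the gap of the GNS Hamiltonian of $\omega$.
\end{enumerate}
All these hypotheses hold for parent Hamiltonians of injective matrix product states, such as the AKLT chain.
\end{corollary}

We return to the dependence on orientation studied in \cite{BNY}. A \emph{half-space with unit normal} $m$ is a set $D=\mathrm{conv}(D)\cap\Z^d$ that, for some real $t$, contains all lattice points with $m\cdot x>t$ and none with $m\cdot x<t$. The freedom on the hyperplane $m\cdot x=t$ allows for the steps that appear when a rational boundary is tilted slightly. Let $\gamma_{\rm edge}(m)$ be the infimum of $\gamma(D)$ over these sets.

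\begin{corollary}\label{cor:directions}
Suppose that neither $\Z^d$ nor any half-space tunnels. Then $\gamma_{\rm edge}$ is lower semicontinuous, so the gapless orientations form a closed set. For every convex body $S\subset\mathbb{R}^d$ with $C^1$ boundary,
\[
\liminf_{L\to\infty}\gamma(LS\cap\Z^d)\ge\min_m\gamma_{\rm edge}(m).
\]
\end{corollary}

Finally, the exceptional case cannot be removed from Theorems \ref{thm:limit}, \ref{thm:domains} and \ref{thm:criterion}.

\begin{theorem}[Tunneling Occurs]\label{thm:example}
There is a nearest neighbor spin-$1$ chain whose only zero-energy state on $\Z$ is a product state, and for which $\Z$ and both half-lines have gap at least $1/5$, while
\[
\gamma([1,L])\le(L-1)4^{2-L}\quad(L\ge2)\qquad\text{and}\qquad\beta_n=O(1/n).
\]
\end{theorem}

\subsection{About the Proofs}
A low-lying excitation of a large system can be spread very thinly, and it then converges locally to a ground state. Weak limits therefore carry almost no information about it. For this reason we do not take a limit of the excitation itself. Compactness is used only to show that a single interaction term couples weakly to low energies (Lemma \ref{lem:compact}). We turn this additive statement into a multiplicative one (Lemma \ref{lem:local}): the energy of the excitation at one place is an exponentially small fraction of its local distance from the ground states. The local gap bounds this distance by the energy nearby. At a maximum of the energy density the two estimates contradict each other, unless the local gap is exponentially small.

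Several ingredients are borrowed. Gaussian time averages combined with Lieb--Robinson bounds come from the proof of exponential clustering \cite{Hastings,NS}. The bound \eqref{knabe} follows from Knabe's averaging argument \cite{Knabe}; the new part of Theorem \ref{thm:criterion} is the convergence. For one-particle operators, limit domains and corner cones are familiar from the theory of limit operators and finite sections \cite{RRS,BS}, and a bulk gap criterion that discards edge states is given in \cite{HMT}.

Because of the compactness step, we obtain no rate of convergence. The lower bounds \eqref{knabe} hold at each finite $n$ without any hypothesis on tunneling.

\section{A Local Method for Low-Energy Excitations}

\subsection{Infinite-volume Hamiltonians}
We omit $\pi$ when it is understood, and write $H$ for $H_\pi$. The dynamics generated by the terms in $D$ is denoted by $\tau_t^D$. We use the Lieb--Robinson bound \cite{NS,NSY19} in the following form. There are $K_0$ and $v\ge4$, depending only on $d$ and $r$, such that for all $D$ and all terms $X\subset D$ and $Y$,
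\begin{equation}\label{LR}
\big\|[\Phi(Y),\tau_t^D(\Phi(X))]\big\|\le K_0\,e^{v|t|-2\,\dist(X,Y)} .
\end{equation}
We also use its standard consequence that, for local $A$ and fixed $t$, $\tau_t^{D\cap B_R}(A)\to\tau_t^D(A)$ in norm as $R\to\infty$, uniformly in $D$.

Let $\pi$ be a finite-energy representation of $\cA_D$. Local observables preserve the domain of \eqref{form}, since they commute with all but finitely many terms. If $D_n$ increases to $D$, the restriction of $\pi$ to $\cA_{D_n}$ has finite energy, and the corresponding forms increase to $q$. By monotone convergence of closed forms \cite{Simon}, their Hamiltonians converge to $H$ in the strong resolvent sense. Taking $D_n$ finite gives
\begin{equation}\label{implement}
e^{itH}\in\pi(\cA_D)'',\qquad e^{itH}\pi(A)e^{-itH}=\pi(\tau_t^D(A)).
\end{equation}
An open interval that contains no spectrum along a subsequence contains no spectrum of the strong resolvent limit. This gives the known direction of our results, in the generality needed here.

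\begin{lemma}\label{lem:mono}
If $D_n$ increases to $D$, then $\gamma(D)\ge\limsup_n\gamma(D_n)$.
\end{lemma}

The following compactness statement is proved in the Appendix.

\begin{lemma}\label{lem:compact}
Let $D_n\to D$, and let $H_n$ be the Hamiltonian of a finite-energy representation of $\cA_{D_n}$. If $0\le E<\gamma(D)$, then for every term $X\subset D$,
\[
\lim_{n\to\infty}\big\|\one_{[0,E]}(H_n)\,\Phi(X)^{1/2}\big\|=0 .
\]
\end{lemma}

\subsection{The local inequality}
The next lemma is the main step of the paper.

\begin{lemma}\label{lem:local}
For every $\Delta>0$ there are $K,c>0$, depending only on $\Delta$, $d$ and $r$, with the following property. Let $H$ be the Hamiltonian of a finite-energy representation of $\cA_D$, let $X\subset D$ be a term, and let $x\in X$, $R\ge2r$ and $E\ge0$. Assume that
\begin{equation}\label{small}
\big\|\one_{[0,E+\Delta]}(H)\,\Phi(X)^{1/2}\big\|\le e^{-R}.
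\end{equation}
Let $F=f(H)$, where $f$ is a bounded real Borel function that vanishes outside $[E-e^{-R},E+e^{-R}]$, and put $u(Y)=\|\Phi(Y)^{1/2}F\|$. Then, for $V=D\cap B_R(x)$ and every finite $W$ with $V\subset W\subset D$,
\begin{equation}\label{localineq}
u(X)^2\le\frac{K|W|e^{-cR}}{\kappa(V,W)}\,\max_{Y\subset W}u(Y)^2 .
\end{equation}
\end{lemma}

\begin{proof}
Put $h=\Phi(X)$, $u=u(X)$, $U=D\cap B_{R-r}(x)$ and $N=\|(1-G^V)F\|$. Note that $X\subset U$. Let $g$ be the centered Gaussian probability density with variance $T=R/v^2$, and define
\[
A=\int g(t)\,\tau_t^D(h)\,dt,\qquad A^U=\int g(t)\,\tau_t^U(h)\,dt .
\]
We estimate $\|FAF\|$ from above and from below.

\medskip\noindent\textbf{Localizing the time average:}
Let $H^\partial$ be the sum of $\Phi(Y)$ over the terms $Y\subset D$ that meet both $U$ and $D\setminus U$. These terms lie in $V$, their distance from $X$ is at least $R-3r$, and there are $O(R^d)$ of them. By \eqref{LR}, the commutator $J(s)=[H^\partial,\tau_s^U(h)]$ satisfies
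\[
\|J(s)\|\le K_1v\,e^{v|s|-R},
\]
where $K_1$ depends only on $d$ and $r$.

The projection $G^V$ annihilates every $\Phi(Y)$ with $Y\subset V$. It therefore annihilates $H^\partial$ and $\tau_s^U(h)$ from both sides. Hence
\[
J(s)=(1-G^V)J(s)(1-G^V),\qquad A^U=(1-G^V)A^U .
\]
Duhamel's formula and \eqref{implement} give
\[
\tau_t^D(h)-\tau_t^U(h)=i\int_0^te^{isH}J(t-s)e^{-isH}\,ds .
\]
The operator $F$ commutes with $e^{isH}$, and $\int g(t)e^{v|t|}dt\le2e^{R/2}$. With $\epsilon=2K_1e^{-R/2}$ we obtain
\[
\|(A-A^U)F\|\le\epsilon N,\qquad\|F(A-A^U)F\|\le\epsilon N^2 .
\]
It follows that
\begin{equation}\label{upper}
\|FAF\|\le\|FA^UF\|+\epsilon N^2\le N\|A^UF\|+\epsilon N^2\le N\|AF\|+2\epsilon N^2 .
\end{equation}

\medskip\noindent\textbf{Using the narrow spectral window:}
Let $\Pi$ be the spectral projection of $H$ for $[E-e^{-R},E+e^{-R}]$, and let $S_t=e^{it(H-E)}$. Then $F=F\Pi$ and $\|(S_t-1)\Pi\|\le e^{-R}|t|$. Moreover,
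\[
e^{-R}\int g(t)|t|\,dt\le e^{-R}\sqrt T\le\tfrac14e^{-R/2}.
\]
Since $F\tau_t^D(h)F=S_t(FhF)S_t^*$ and $\|FhF\|=u^2$, we have $\|FAF-FhF\|\le u^2/2$. Thus
\begin{equation}\label{lower}
\|FAF\|\ge u^2/2 .
\end{equation}
In the same way, $\tau_t^D(h)F=S_t(hF)S_t^*$ and $\|hF\|\le u$ imply
\[
\big\|AF-e^{-T(H-E)^2/2}hF\big\|\le e^{-R/2}u .
\]
Splitting the spectrum of $H$ at $E+\Delta$ and using \eqref{small} gives
\[
\big\|e^{-T(H-E)^2/2}h^{1/2}\big\|\le e^{-R}+e^{-T\Delta^2/2}.
\]
Set $c=\min\{1/2,\Delta^2/v^2\}$ and $a=e^{-cR/2}$. The last two estimates yield $\|AF\|\le3au$.

\medskip\noindent\textbf{Combining the bounds:}
We have $\epsilon\le2K_1a^2$. So \eqref{upper} and \eqref{lower} give $u^2\le6aNu+8K_1a^2N^2$, and therefore
\[
u\le(6+\sqrt{8K_1})\,aN .
\]
Finally, the definition of $\kappa$ gives
\[
N^2=\|F(1-G^V)F\|\le\frac{\|FH^WF\|}{\kappa(V,W)}\le\frac1{\kappa(V,W)}\sum_{Y\subset W}u(Y)^2 .
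\]
The number of terms in $W$ is at most a constant times $|W|$, and \eqref{localineq} follows.
\end{proof}

\section{Convergence of the Spectral Gap}

\begin{proof}[Proof of Theorem \ref{thm:domains}]
Limit domains exist by a diagonal argument, so we may assume that $E=\liminf_n\gamma(D_n)$ is finite. Passing to a subsequence, choose finite-energy representations of $\cA_{D_n}$, with Hamiltonians $H_n$, and points $\lambda_n\in\spec(H_n)\setminus\{0\}$ such that $\lambda_n\to E$.

Let $F_n$ be the spectral projection of $H_n$ for the open interval with center $\lambda_n$ and radius $\min\{\lambda_n,1/n\}$. It is nonzero, and its range is orthogonal to $\ker H_n$. Hence
\[
M_n=\sup_{Y\subset D_n}\|\Phi(Y)^{1/2}F_n\|\in(0,1].
\]
Choose a term $X_n\subset D_n$ with $\|\Phi(X_n)^{1/2}F_n\|\ge M_n/2$, and translate so that $0\in X_n$. Along a further subsequence, $X_n=X$ is constant and $D_n$ converges to a limit domain $D$.

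If $\gamma(D)\le E$, we are done. Otherwise choose $\Delta>0$ with $E+\Delta<\gamma(D)$. Fix $R\ge2r$ and a finite set $W$ with $D\cap B_R\subset W\subset D$. For large $n$ we have $D_n\cap B_R=D\cap B_R$ and $W\subset D_n$, the interval defining $F_n$ lies in $[E-e^{-R},E+e^{-R}]$, and \eqref{small} holds for $H_n$ by Lemma \ref{lem:compact}. Lemma \ref{lem:local} then gives
\[
\frac{M_n^2}4\le\frac{K|W|e^{-cR}}{\kappa(D\cap B_R,W)}\,M_n^2 .
\]
Dividing by $M_n^2$ proves \eqref{tunnel}, with constants independent of $R$ and $W$. Thus $D$ tunnels.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
The sets $\Lambda_L-Lp$ increase to $C_p$. By Lemma \ref{lem:mono},
\[
\limsup_{L\to\infty}\gamma(\Lambda_L)\le\gamma_*:=\min_p\gamma(C_p).
\]
It suffices to prove exponential decay under the assumption $\liminf_L\gamma(\Lambda_L)<\gamma_*$.

\medskip\noindent\textbf{Cones:}
Write $P=\{y:a_i\cdot y\ge\alpha_i\text{ for all }i\}$, with one inequality for each facet and with $a_i\in\Z^d$ and $\alpha_i\in\Z$. For a non-empty face $Q$, including $Q=P$, let $I_Q$ be the set of facets that contain $Q$, and define
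\[
C_Q=\{x\in\Z^d:a_i\cdot x\ge0\text{ for }i\in I_Q\}.
\]
Let $p=p_1,\dots,p_\ell$ be the vertices of $Q$, and put $w=\sum_j(p_j-p)$. Then $a_i\cdot w=0$ for $i\in I_Q$, and $a_i\cdot w>0$ for $i\in I_{\{p\}}\setminus I_Q$. So the translates $C_p-kw$ increase to $C_Q$ as $k\to\infty$. Lemma \ref{lem:mono} gives $\gamma(C_Q)\ge\gamma(C_p)\ge\gamma_*$.

\medskip\noindent\textbf{Limit domains:}
We claim that every limit domain $D=\lim_k(\Lambda_{L_k}-x_k)$ is a lattice translate of some $C_Q$. Along a subsequence, the non-negative integers $s_i=a_i\cdot x_k-L_k\alpha_i$ are constant for $i$ in some set $I$ and tend to infinity for $i\notin I$. Then
\[
D=\{x\in\Z^d:a_i\cdot x\ge-s_i\text{ for }i\in I\}.
\]
The face $Q=\{y\in P:a_i\cdot y=\alpha_i\text{ for }i\in I\}$ is non-empty, since it contains the limit points of $x_k/L_k$. If $j\in I_Q$, there is a constant $C$ such that
\[
a_j\cdot y-\alpha_j\le C\sum_{i\in I}(a_i\cdot y-\alpha_i)
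\]
at every vertex $y$ of $P$, because the left side vanishes at each vertex where the sum does. The inequality extends to $P$ by convexity. Taking $y=x_k/L_k$ shows that $s_j$ is bounded. Thus $I=I_Q$. For a vertex $p$ of $Q$ and any $k$ in the subsequence, $D=C_Q-(x_k-L_kp)$.

\medskip\noindent\textbf{The exceptional case:}
All limit domains therefore have gap at least $\gamma_*$. By Theorem \ref{thm:domains}, some $C_Q$ tunnels. With $p$, $\ell$ and $w$ as above, let $y_L=Lp+\lfloor L/\ell\rfloor w$. This lattice point satisfies $a_i\cdot y_L=L\alpha_i$ for $i\in I_Q$, and it lies within a bounded distance of $L$ times the barycenter of the vertices of $Q$. Hence, for some $c'>0$ and all large $L$,
\[
C_Q\cap B_{\lfloor c'L\rfloor}\subset\Lambda_L-y_L\subset C_Q .
\]
Applying \eqref{tunnel} with $W=\Lambda_L-y_L$ gives $\gamma(\Lambda_L)\le C|\Lambda_L|e^{-c\lfloor c'L\rfloor}$, which decays exponentially.
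\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:directions}]
The sets $\{x\in\Z^d:m\cdot x\ge-k\}$ increase to $\Z^d$, so $\gamma(\Z^d)\ge\gamma_{\rm edge}(m)$ for every $m$. The property $D=\mathrm{conv}(D)\cap\Z^d$ is preserved under limits.

Let $m_n\to m$, and choose half-spaces $D_n$ with normals $m_n$ and $\gamma(D_n)\le\gamma_{\rm edge}(m_n)+1/n$. Every limit domain is $\Z^d$ or a half-space with normal $m$. Theorem \ref{thm:domains} gives $\liminf_n\gamma_{\rm edge}(m_n)\ge\gamma_{\rm edge}(m)$.

The normal to $\partial S$ is uniformly continuous. So every limit domain of the sets $LS\cap\Z^d$ is $\Z^d$ or a half-space, and Theorem \ref{thm:domains} gives the last statement.
\end{proof}

\section{The Bulk Gap in the Presence of Edge States}

\begin{proof}[Proof of Theorem \ref{thm:edge}]
Choose $\Delta>0$ with $E+\Delta<\gamma(\Z^d)$, and let $K,c$ be as in Lemma \ref{lem:local}. Since $\Z^d$ does not tunnel, there are $R\ge2r$ and a finite set $W\supset B_R$ such that
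\[
K|W|e^{-cR}\le\tfrac12\,\kappa(B_R,W).
\]
There is also a radius $\rho$, with $W\subset B_\rho$, such that \eqref{small} holds in every finite-energy representation of $\cA_D$ whenever $x\in X$ and $B_\rho(x)\subset D$. Otherwise, after translating $x$ to the origin and passing to a subsequence, we would contradict Lemma \ref{lem:compact} for a sequence $D_n\to\Z^d$.

Partition $(0,E]$ into intervals $I_1,\dots,I_\ell$ of length at most $e^{-R}$. Fix $j$ and $\eta>0$, and let
\[
F=f(H),\qquad f(\lambda)=\lambda^{-1/2}\one_{I_j\cap[\eta,\infty)}(\lambda).
\]
Then $u(Y)^2\le\|FHF\|\le1$ for every term $Y\subset D$. We apply Lemma \ref{lem:local} with $E$ replaced by a point of $I_j$ and $W$ replaced by $x+W$. If $x\in X$ and $\dist(X,\Z^d\setminus D)>\rho$, it gives
\[
u(X)^2\le\tfrac12\max_{Y\subset B_\rho(x)}u(Y)^2 .
\]
By induction, $u(X)^2\le2^{-k}$ whenever $\dist(X,\Z^d\setminus D)>k\rho$. Since $\one_{I_j\cap[\eta,\infty)}(H)\psi=FH^{1/2}\psi$, such terms satisfy
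\[
\big\|\Phi(X)^{1/2}\one_{I_j\cap[\eta,\infty)}(H)\psi\big\|\le2^{-k/2}\|H^{1/2}\psi\| .
\]
Let $\eta\to0$ and sum over $j$. The component of $\psi$ in $\ker H$ is annihilated by $\Phi(X)$. The theorem follows with $C=2\ell^2$ and $\mu=(\log2)/\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
We prove \eqref{knabe} first on the torus and then in infinite volume. The convergence is proved last.

\medskip\noindent\textbf{The bound on the torus:}
Let $H$ be the periodic Hamiltonian and $M=(2n+1)^d$. Let $s(X,Y)\le M$ be the number of translates of $B_n$ that contain $X\cup Y$, and let $s'(X)$ be the number of translates of $B_{n'}$ that contain $X$. Then $s'(X)\ge M(1-O(n^{-1/2}))$, and $s(X,Y)\ge M(1-O(n^{-1}))$ if $X\cap Y\ne\emptyset$. By \eqref{beta}, the operators
\[
\Theta_z=(H^{B_n+z})^2+\tfrac1nH^{B_n+z}-\beta_nH^{B_{n'}+z}
\]
are non-negative. Expanding the squares, with sums over ordered pairs of terms, gives
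\begin{align}
M(H^2-b_nH)={}&\sum_z\Theta_z+\sum_{X\cap Y=\emptyset}(M-s(X,Y))\,\Phi(X)\Phi(Y)+\sum_Xc_X\Phi(X)\label{sos}\\
&+\frac12\sum_{X\cap Y\ne\emptyset}(M-s(X,Y))\big(\Phi(X)\Phi(Y)+\Phi(Y)\Phi(X)+\Phi(X)+\Phi(Y)\big),\nonumber
\end{align}
where
\[
c_X=\beta_ns'(X)-Mb_n-\frac{s(X,X)}n-\sum_{Y:\,Y\cap X\ne\emptyset}(M-s(X,Y)).
\]
If $K_*$ is large enough, then $c_X\ge0$. Products of terms with disjoint supports are non-negative, and the operator in the last bracket of \eqref{sos} is at least $(\Phi(X)+\Phi(Y))^2$. Thus $H^2\ge b_nH$, and $\gamma_L^{\rm per}\ge b_n$.

\medskip\noindent\textbf{The bound in infinite volume:}
Let $\psi$ have bounded spectral support in a finite-energy representation of $\cA_{\Z^d}$. The vectors $\Phi(X)\psi$ and $H\psi$ lie in the form domain, so
\[
\sum_X\sum_Y\langle\Phi(X)\psi,\Phi(Y)\psi\rangle=\sum_X\langle\Phi(X)\psi,H\psi\rangle=\|H\psi\|^2 .
\]
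The summands with $X\cap Y\ne\emptyset$ are absolutely summable because $q(\psi)<\infty$, and the others are non-negative. The double series therefore converges absolutely, and \eqref{sos} holds as an identity of expectation values in $\psi$. This gives $\|H\psi\|^2\ge b_n\langle\psi,H\psi\rangle$. Hence $\gamma(\Z^d)\ge b_n$, and $\limsup_n\beta_n\le\gamma(\Z^d)$.

\medskip\noindent\textbf{Convergence:}
Assume that $\Z^d$ does not tunnel. Since $\beta_n\ge0$, we may assume that $\gamma(\Z^d)>0$. Fix $0<E<\gamma(\Z^d)$ and $a>0$, and write $H_n=H^{B_n}$. Decompose an arbitrary vector as $\psi=\psi'+\psi''$, where $\psi'=\one_{[0,E]}(H_n)\psi$. Then
\[
\langle\psi'',H^{B_{n'}}\psi''\rangle\le\langle\psi'',H_n\psi''\rangle\le E^{-1}\langle\psi,H_n^2\psi\rangle .
\]
Theorem \ref{thm:edge}, applied with $D=B_n$, gives
\[
\langle\psi',H^{B_{n'}}\psi'\rangle\le C'n^de^{-\mu\sqrt n}\langle\psi,H_n\psi\rangle .
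\]
By the Cauchy--Schwarz inequality,
\[
H^{B_{n'}}\le\frac{1+a}{E}H_n^2+\Big(1+\frac1a\Big)C'n^de^{-\mu\sqrt n}H_n\le\frac{1+a}E\Big(H_n^2+\frac1nH_n\Big)
\]
for all large $n$. Thus $\liminf_n\beta_n\ge E/(1+a)$. Letting $E\uparrow\gamma(\Z^d)$ and $a\downarrow0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sdp}]
(i) Fix $n$. For large $k$, the products discarded from $H^2$ in forming $[H^2]_k$ have $X\cap Y=\emptyset$ and $s(X,Y)=0$. Removing them from both sides of \eqref{sos} expresses $[H^2]_k-b_nH$ as a translation invariant sum of non-negative operators, each supported on $k$ sites. So $\delta_k\ge b_n$ for large $k$, and Theorem \ref{thm:criterion} applies.

(ii) The assumption implies that $\gamma(H_\pi)=\gamma(\Z^d)$ for every finite-energy representation $\pi$. In view of (i) and Theorem \ref{thm:criterion}, it remains to prove $\limsup_L\gamma_L^{\rm per}\le\gamma(\Z^d)$.

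Choose a subsequence that realizes the limit superior and along which unit zero-energy vectors $\Omega_L$ on the tori converge locally to a state $\omega'$. For local $A$, the Fourier transform of the spectral measure of $A\Omega_L$ converges pointwise to $\omega'(A^*\tau_t^{\Z^d}(A))$. These measures therefore converge weakly to the corresponding spectral measure in the GNS representation of $\omega'$. So the GNS Hamiltonian of $\omega'$ has gap at least $\limsup_L\gamma_L^{\rm per}$, and this gap equals $\gamma(\Z^d)$.

Now consider a parent Hamiltonian of an injective matrix product state $\omega$. As usual, the range is taken large enough that the ground states on long intervals are exactly the matrix product vectors. We use the following facts from \cite{FNW}. The state $\omega$ is pure, and large rings have zero-energy vectors. On intervals, $\gamma([a,b])\ge\gamma_0>0$, and the rank of $G^{[a,b]}$ is bounded. By exponential convergence of the transfer operator, there are $C$ and $\theta<1$ such that
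\begin{equation}\label{mps}
\big\|G^{[a,b]}AG^{[a,b]}-\omega(A)G^{[a,b]}\big\|\le C\theta^\ell\|A\|,\qquad A\in\cA_{[a+\ell,b-\ell]} .
\end{equation}
The uniform gap excludes tunneling.

Let $\pi$ be a finite-energy representation, and let $Q_n$ project onto the vectors annihilated by all terms in $(-\infty,-n]$ and in $[n,\infty)$. For $\psi$ in the form domain, $\langle\psi,(1-Q_n)\psi\rangle$ is at most $\gamma_0^{-1}$ times the energy of these terms. Hence $Q_n\uparrow1$ strongly.

The maps in \eqref{mps} take values in matrix algebras of bounded size, so their completely bounded norms are also $O(\theta^\ell)$. We may thus apply \eqref{mps} on the two half-lines at once. It follows that the state of any unit vector in the range of $Q_n$, restricted to the complement of $[-n-\ell,n+\ell]$, is within $O(\theta^\ell)$ in norm of the product of the two half-line restrictions of $\omega$. The same holds for $\omega$ itself. A state that approaches $\omega$ in norm outside growing finite sets is normal with respect to $\omega$, because restriction to the complement of a finite set preserves its singular part. These vectors are dense, so $\pi$ is a multiple of the GNS representation of $\omega$.
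\end{proof}

\begin{remark}\label{rem:kink}
Representations without ground states cannot be left out of the definition of $\gamma(D)$. Consider the spin-$1/2$ chain whose terms are the projections onto $\ket{\!\downarrow\uparrow}$ and onto $(\ket{\!\uparrow\uparrow\downarrow}-\ket{\!\uparrow\downarrow\downarrow})/\sqrt2$. The number of pairs $\downarrow\uparrow$ is conserved, and a single kink $\uparrow\cdots\uparrow\downarrow\cdots\downarrow$ hops freely. The zero-energy states on $\Z$ and on half-lines are the mixtures of the two fully polarized states. On $\Z$ their GNS gaps are at least $1$, since every local spin flip creates a pair $\downarrow\uparrow$. Nevertheless $\gamma([1,L])=1-\cos(\pi/(L-1))$ for $L\ge3$. This is accounted for by the one-kink representation, which has finite energy and is gapless. In particular $\gamma(\Z)=0$.
\end{remark}

\section{A Chain with an Exponentially Small Gap}

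We prove Theorem \ref{thm:example} with a variant of the two species PVBS chain in which the particles repel and cannot pass each other. The single-site basis is $\ket0,\ket a,\ket b$. Let $n^a=\proj a$, $n^b=\proj b$ and $n=n^a+n^b$. The interaction is the projection
\[
h_{x,x+1}=\proj{\phi_a}+\proj{\phi_b}+n_xn_{x+1},\qquad\phi_a=\frac{\ket{0a}-2\ket{a0}}{\sqrt5},\qquad\phi_b=\frac{\ket{b0}-2\ket{0b}}{\sqrt5}.
\]
It conserves the ordered sequence of particles. Species $a$ drifts to the right, and species $b$ drifts to the left.

\medskip\noindent\textbf{Infinite volumes:}
The inequality $|\xi-2\zeta|^2\ge2|\zeta|^2-|\xi|^2$ implies
\begin{equation}\label{telescope}
5h_{x,x+1}\ge2n^a_x-n^a_{x+1}+2n^b_{x+1}-n^b_x .
\end{equation}
On doubly occupied bonds this holds because the right side is at most $4$. Summing over bonds gives
\[
5H^{[j,k]}\ge\sum_{x=j}^kn_x-2n^b_j-2n^a_k .
\]
On $\Z$ or a half-line, every vector of finite energy therefore has finite expected particle number $N$. So the projections onto configurations that are empty outside $[-k,k]$ increase to the identity, and every finite-energy representation is a multiple of the one built on the empty configuration. On $\Z$ we obtain $5H\ge N$. Thus $\gamma(\Z)\ge1/5$, and the empty state is the only zero-energy state.

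On $[0,\infty)$ we obtain $5H\ge N-2n_0^b$. This gives $H\ge1/5$ in the sector with one particle $a$. In the sector with one particle $b$, we have $5H=T^*T$, where $T=1-2S^*$ and $S$ is the isometric shift. Since $TT^*\ge1$, the nonzero spectrum is at least $1/5$.

If there are two or more particles, we keep only the hopping of the rightmost particle and its repulsion from the preceding one. Fix the positions of all particles but the rightmost, the last of them being at $y$. By \eqref{telescope}, five times the remaining one-particle form on $[y+1,\infty)$ is at least
\[
\|\psi\|^2-2|\psi(y+1)|^2+5|\psi(y+1)|^2\ge\|\psi\|^2 .
\]
Hence $\gamma([0,\infty))\ge1/5$. A reflection combined with the exchange of $a$ and $b$ gives the same bound for the other half-line.

\medskip\noindent\textbf{Finite volumes:}
Consider the sector with one particle $b$ at $y$ and one particle $a$ at $z>y$. A zero-energy vector vanishes when $z=y+1$, and the hopping constraints then force it to vanish everywhere. On $[1,L]$, the vector $\Psi(y,z)=2^{z-y}$ is annihilated by all hopping terms. Its energy is $4(L-1)$, and $\|\Psi\|^2\ge4^{L-1}$. Therefore $\gamma([1,L])\le(L-1)4^{2-L}$.

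\medskip\noindent\textbf{The finite-size criterion:}
In the same sector on $B_n$, take $\Psi(y,z)=f(z-y)$ with $f(k)=2^k-\frac{20}{11}2^{-k}$. Then
\[
g(k):=f(k+1)-2f(k)=\tfrac{30}{11}2^{-k},\qquad f(1)=\tfrac{12}{11}.
\]
Suppose that $-n<y$ and $z<n$. For $k=z-y\ge2$ we have $(H^{B_n}\Psi)(y,z)=\frac25(g(k-1)-2g(k))=0$. For $k=1$ we have $(H^{B_n}\Psi)(y,z)=f(1)-\frac45g(1)=0$. The remaining values of $H^{B_n}\Psi$, at $y=-n$ or $z=n$, are $O(2^{-k})$. Consequently
\[
\|H^{B_n}\Psi\|^2=O(1),\qquad\langle\Psi,H^{B_n}\Psi\rangle=O(n),\qquad\langle\Psi,H^{B_{n'}}\Psi\rangle\ge2n'f(1)^2 .
\]
Inserting $\Psi$ into \eqref{beta} gives $\beta_n=O(1/n)$. This proves Theorem \ref{thm:example}.\qed

\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
Suppose that the statement fails. Along a subsequence there are then unit vectors $\chi_n$ in the range of $\one_{[0,E]}(H_n)$ with $\langle\chi_n,\Phi(X)\chi_n\rangle\ge a>0$. We construct a finite-energy representation of $\cA_D$ in which these vectors have a limit of zero energy.

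Fix a free ultrafilter, and let $\cK$ be the ultraproduct of the representation spaces. Its elements are bounded sequences $\xi=(\xi_n)$ modulo null sequences, and the inner product is the limit along the ultrafilter. Bounded sequences of operators act on $\cK$. A local observable in $\cA_D$ belongs to $\cA_{D_n}$ for large $n$, so we obtain a representation $\pi$ of $\cA_D$ on $\cK$. Let $U_t=(e^{itH_n})$. By \eqref{implement} and the uniform approximation of the dynamics stated after \eqref{LR},
\[
U_t\pi(A)U_t^*=\pi(\tau_t^D(A)).
\]

Let $\cD\subset\cK$ consist of the vectors that have a representative with $\sup_nq_n(\xi_n)<\infty$, where $q_n$ is the form of $H_n$. Let $\cK_0$ be the closure of $\cD$. The space $\cD$ is invariant under $U_t$ and under local observables. Considering finite partial sums shows that
\begin{equation}\label{fatou}
\sum_{Y\subset D}\langle\xi,\pi(\Phi(Y))\xi\rangle\le\lim_nq_n(\xi_n),\qquad\xi\in\cD .
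\end{equation}
From now on we restrict to $\cK_0$. There $\pi$ has finite energy, and we call its Hamiltonian $H$. By \eqref{implement}, $e^{-itH}U_t$ commutes with $\pi(\cA_D)$, and therefore with $e^{isH}$. So $U_t$ commutes with $e^{isH}$ for all $s$ and $t$.

Choose $E'$ with $E<E'<\gamma(D)$. Let $f$ be a real, smooth, compactly supported function with $f=1$ on $[0,E]$ and $f=0$ on $[E',\infty)$. Write $f(\lambda)=\int\hat f(t)e^{it\lambda}dt$, and let $F=(f(H_n))$. The estimate
\[
\big\|(e^{itH_n}-e^{it'H_n})\xi_n\big\|^2\le2|t-t'|\,q_n(\xi_n)
\]
shows that, for $\xi\in\cD$, the Riemann sums for $\int\hat f(t)e^{itH_n}\xi_n\,dt$ converge uniformly in $n$. Thus $F=\int\hat f(t)U_t\,dt$ on $\cK_0$, and $F$ commutes with $e^{isH}$.

The closed subspace $\cM=\{\xi\in\cK_0:F\xi=\xi\}$ therefore reduces $H$, and it contains $\chi=(\chi_n)$. Every $\xi\in\cM$ has the representative $(f(H_n)\xi_n)$, whose entries have spectral support in $[0,E']$. By \eqref{fatou}, $q(\xi)\le E'\|\xi\|^2$ on $\cM$. So the spectrum of $H$ on $\cM$ lies in $[0,E']$. Since $E'<\gamma(D)$, the operator $H$ vanishes on $\cM$. In particular $\langle\chi,\pi(\Phi(X))\chi\rangle=0$, which contradicts the choice of the vectors $\chi_n$.
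\end{proof}

\end{document}
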